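\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Small Julia sets shrink in the mean]{Small Julia sets of infinitely renormalizable rational maps shrink in the mean}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $J_\infty$ be the intersection of a nested sequence of cycles of small Julia sets of a rational map. The degree, the number of critical points in $J_\infty$ and the combinatorics are arbitrary. The small Julia sets need not shrink to points, but we prove that they always shrink in the mean along orbits. We deduce that $J_\infty$ carries a single invariant probability measure, that with this measure it is isomorphic to an odometer, and that the Lyapunov exponent is zero. This answers a question of Weixiao Shen for all polynomials.
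\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational function of degree at least $2$. A {\it simple cycle} of period $p$ is a family of continua $A_k$, $k\in\Z/p\Z$, with the following properties. First, $f(A_k)=A_{k+1}$. Second, each $A_k$ is the filled Julia set of a polynomial-like restriction of $f^p$ of degree at least $2$, see \cite{DH}. Third, two sets with different indices are either disjoint or have exactly one common point, which is a repelling periodic point and separates neither of them. For $z^2+c$ these are the cycles of small Julia sets of the simple renormalizations \cite{mcm}.

We assume that $f$ is {\it infinitely renormalizable}: it has simple cycles $(J_{n,k})_{k\in \Z/p_n\Z}$ of periods $p_1<p_2<\cdots$ such that $J_{n+1,0}\subset J_{n,0}$. Then $p_n$ divides $p_{n+1}$. Put
$$\cO_n=\bigcup_k J_{n,k},\qquad J_\infty=\bigcap_n\cO_n .$$
The set $J_\infty$ is compact, forward invariant, and contains at least one critical point. It contains no periodic points (Sect.~\ref{prel}). Hence each of its points lies in just one set $J_{n,k}$ for every $n$, and the indices define a semiconjugacy $\pi$ from $f:J_\infty\to J_\infty$ onto the {\it odometer}, the map $y\mapsto y+1$ of $\varprojlim\Z/p_n\Z$.

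If the diameters of the $J_{n,k}$ tend to zero, then $\pi$ is a homeomorphism. This is the case in the presence of complex a priori bounds, which are known for real quadratic maps and for several classes of complex ones, see for instance \cite{Su}, \cite{kahn}, \cite{DL}, \cite{KKL}. It is not the case in general. In examples going back to Douady and Hubbard, $J_\infty$ contains non-trivial continua and the Julia set is not locally connected \cite{Mi0}, \cite{So}, \cite{L}; see also \cite{CP}. One may then ask how much of the odometer picture survives.

Levin and Przytycki \cite{LP1} proved for quadratic polynomials that $J_\infty$ contains no hyperbolic set and has zero entropy. They conjectured that it carries no measure with positive Lyapunov exponent, and in \cite{LP2} they confirmed this for quadratic polynomials with infinitely many satellite renormalizations. Both papers rest on the combinatorics of rays in degree two. They were motivated by a question of Shen, recorded in \cite{LP2} and posed for an arbitrary polynomial: can the upper Lyapunov exponent be positive at a critical value around which the map is infinitely renormalizable? For the Lebesgue measure on $J_\infty$, see Lim \cite{Lim}.

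Our main result says that the shrinking of small Julia sets, which can fail uniformly, never fails on average. Here $\dist$ is the spherical distance.

\begin{theorem}\label{thm:mean}
For every infinitely renormalizable rational function $f$,
$$\delta_n:=\max_k\ \max_{z,w\in J_{n,k}}\ \frac1{p_n}\sum_{i=0}^{p_n-1}\dist(f^i(z),f^i(w))\longrightarrow 0\qquad (n\to\infty).$$
\end{theorem}

Nothing is assumed about the combinatorics, the moduli of the renormalizations, the number of critical points in $J_\infty$, or the dynamics of $f$ elsewhere. Theorem \ref{thm:mean} and its proof give a full description of the measurable dynamics on $J_\infty$.

\begin{theorem}\label{thm:erg}
The map $f:J_\infty\to J_\infty$ has exactly one invariant probability measure $\mu$. The map $\pi$ is an isomorphism between $(J_\infty,f,\mu)$ and the odometer with its Haar measure. The Lyapunov exponent $\chi(\mu)=\int\log|Df|\,d\mu$ is zero.
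\end{theorem}

\begin{coro}\label{cor:shen}
$\displaystyle\limsup_{m\to\infty}\frac1m\log\max_{J_\infty}|Df^m|\le0$. In particular, $J_\infty$ contains no hyperbolic set, and the upper Lyapunov exponent at a critical value in $J_\infty$ is never positive.
\end{coro}

So the answer to Shen's question is negative in every degree, and the conjecture of \cite{LP1} holds for all rational maps.

\begin{coro}\label{cor:phys}
Every orbit that converges to $J_\infty$ is equidistributed with respect to $\mu$. The support of $\mu$ is the only minimal subset of $J_\infty$, and it lies in $\omega(x)$ for each $x\in J_\infty$. If $f$ is a polynomial with all its finite critical values in $J_\infty$, then the orbit of Lebesgue almost every point of $J(f)$ is equidistributed with respect to $\mu$.
\end{coro}

Thus $\mu$ is a physical measure whenever such a Julia set has positive area, as in \cite{BC} and \cite{AL}. For indifferent fixed points, unique ergodicity was proved by Avila and Cheraghi \cite{AC} (quadratic polynomials of high type) and by P\'erez-Marco \cite{PM} (hedgehogs). As in \cite{PM}, we use polynomial approximation to make ergodic averages holomorphic.

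The proof has two ingredients besides the separation theorem of Goldberg and Milnor \cite{GM}. The first is a length--area argument. If a definite fraction of the $p$ sets of a cycle were large, some of them would run side by side in a channel where the escaping points have area $o(1/p)$. There $f^p$ is close to the identity, and a degree count shows that no preperiodic ray of low generation can enter the channel. So the preperiodic rays that enclose the small Julia sets have short tails on average. The second ingredient deals with the periodic rays, whose tails can be long. We follow the level curves of a holomorphic ergodic average from these rays to the preperiodic ones.

\section{Preliminaries}\label{prel}

{\bf (A)}. {\it Reduction to polynomials.} A point of $\cO_n$ whose period is less than $p_n$ lies in two of the sets $J_{n,k}$, so it is repelling. As $f$ has finitely many critical points and non-repelling cycles, we can fix $m$ such that all cycles in $\cO_m$ are repelling and all critical points in $\cO_m$ belong to $J_\infty$.

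Straighten the polynomial-like map $f^{p_m}$ near $J_{m,0}$ by a quasiconformal conjugacy \cite{DH}. We get a polynomial $g$ with only repelling cycles in $\C$. The sets $J_{n,k}$ with $n>m$ and $p_m|k$ become nested simple cycles of $g$. A critical point of $f$ is not a common point of two sets of a simple cycle. Therefore the critical values of $f^{p_m}|_{J_{m,0}}$ lie in $\bigcap_n\bigcup_{p_m|k}J_{n,k}$, which corresponds to the set $J_\infty$ of $g$.

To estimate $\delta_n$ up to a factor $2$, it is enough to consider one index $k$. Indeed, $f^j(J_{n,k})=J_{n,k+j}$, and any $p_n$ consecutive times are covered by two blocks of length $p_n$ starting at the index $k$. By uniform continuity, Theorem \ref{thm:mean} for $g$ now implies it for $f$. The absence of periodic points in $J_\infty$ also passes from $g$ to $f$. So until the end of Sect.~\ref{thm1} we assume:
\begin{equation}\label{R}
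\begin{gathered}
f\mbox{ is a monic polynomial of degree }d\ge2,\mbox{ all its cycles in }\C\mbox{ are}\\
\mbox{repelling, and all its finite critical values belong to }J_\infty.
\end{gathered}
\end{equation}
Then $J=J(f)$ is a nowhere dense continuum with connected complement. We use the Euclidean metric from now on. We fix a level $n$ and write
$$p=p_n,\qquad F=f^p,\qquad A_k=J_{n,k},\qquad \cO=\cO_n.$$
The symbol $o(1)$ refers to $n\to\infty$. Constants denoted by $C$ do not depend on $n$.

\medskip

{\bf (B)}. {\it Depth.} Let $G$ be the Green function of $\C\setminus J$. The {\it depth} of $z$ is $t(z)=-\log_dG(z)$, with $t=+\infty$ on $J$. Thus $t(f(z))=t(z)-1$. The sets $D_s=\{t\ge s\}$ are closed Jordan discs which decrease to $J$, so $\area(D_s\setminus J)\to0$ as $s\to\infty$. We parametrize an external ray $R$ by depth, and write $R(\infty)$ for its landing point.

For $z\notin J$ let $\Delta(z)=B(z,\dist(z,J)/4)$, and let $\Delta(E)=\bigcup_{z\in E}\Delta(z)$. By Harnack's inequality there is $C_0$ such that, on $\Delta(z)$, the depth differs from $t(z)$ by at most $C_0$, and the external angle differs from that of $z$ by at most $C_0d^{-t(z)}$. By Koebe's theorem, $|R'(s)|\le C\dist(R(s),J)$ for $s\ge0$. A given point lies in $\Delta(R(s))$ only for $s$ in an interval of length $2C_0$. So the Cauchy--Schwarz inequality gives, for a segment $\sigma=R[s,s+\ell]$ with $s\ge0$,
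\begin{equation}\label{LA}
(\length\sigma)^2\le C\,\ell\,\area\Delta(\sigma).
\end{equation}

\medskip

{\bf (C)}. {\it Fixed rays.} A {\it vertex} is a point at which at least two $F$-fixed rays land. All rays landing at a vertex are then fixed. Let $\Gamma$ be the union of the vertices and of the rays landing at them; $f(\Gamma)=\Gamma$.

Two rays together with their common vertex form a {\it line}. The two components of its complement are its {\it sides}. The rays at one vertex cut $\C$ into {\it sectors}. The components of $\C\setminus\Gamma$ are the {\it basic regions}. Two points outside $\Gamma$ lie in the same basic region unless some line separates them. The points of a sector that are close to its vertex lie in one basic region. Every point of $\Gamma$ is on the boundary of at least two basic regions. We put
$$\Gamma'=F^{-4}(\Gamma)\setminus\Gamma .$$

Call a fixed point of $F$ {\it rotating} if no fixed ray lands at it. Since all cycles are repelling, \cite[Theorem 3.3]{GM} says that {\it each basic region contains exactly one rotating fixed point}. (Fixed rays that land alone are slits and do not affect the partition.) We also use that the components of a connected polynomial Julia set minus a repelling periodic point correspond one-to-one to the sectors cut out by the rays landing there \cite[Sect.~6.1]{mcm}.

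\begin{lemma}\label{sep}
A basic region meets at most one of the sets $A_k$.
\end{lemma}

\begin{proof}
Let $\phi$ conjugate $F$ near $A=A_k$ to a polynomial $g$. Suppose that a fixed ray of $F$ lands at $x\in A$. The image of its tail under $\phi$ is a locally invariant path outside $J(g)$ that lands at $\phi(x)$. By Lindel\"of's theorem, a fixed ray of $g$ lands at $\phi(x)$, and then all $g$-rays at $\phi(x)$ are fixed. In particular, rotating fixed points of $g$ correspond to rotating fixed points of $F$.

Let a basic region $W$ meet $A$, and take a non-fixed $z\in W\cap A$. Let $\phi(\alpha)$ be the rotating fixed point in the basic region of $g$ that contains $\phi(z)$. If $\alpha\notin W$, a line separates $z$ from $\alpha$. Its vertex $x$ then lies in $A$ and separates $z$ from $\alpha$ in $A$. So two fixed rays of $g$ landing at $\phi(x)$ separate $\phi(z)$ from $\phi(\alpha)$, a contradiction.

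Thus the rotating fixed point of $W$ is $\alpha\in A$. At least two $g$-rays land at $\phi(\alpha)$, so $\alpha$ separates $A$ and belongs to no other $A_j$. Hence $W$ determines $k$.
\end{proof}

By the lemma, the number of sets $A_k$ through a periodic point is at most the number of rays landing there. On the other hand, a point of $\cO_n$ of period $r$ lies in at least $p_n/r$ of them. So {\it $J_\infty$ contains no periodic points}. By (\ref{R}), no critical value of an iterate of $f$ lies in $\Gamma$.

We denote by $\cW_k$ the union of the basic regions that meet $A_k$. The sets $\cW_k$, $k\in\Z/p\Z$, are pairwise disjoint.

\section{A combinatorial alternative}\label{comb}

For quadratic polynomials the domains constructed in this section are the usual pullbacks of the characteristic sector, compare \cite{Mi1} and \cite[Sect.~2]{LP1}.

\begin{lemma}\label{sector}
Every sector meets $\cO$.
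\end{lemma}

\begin{proof}
Suppose a sector $S$ does not. Then it contains no critical value. Pull $S$ back along the cycle of its vertex. The pullback is univalent, so it is bounded by a single line. It is therefore a sector, it misses $\cO$, and its angular width is $d$ times smaller. After $p$ steps we are back at $S$, which is absurd.
\end{proof}

As $p\ge2$, there is at least one line. If its vertex separates $A_0$, then it does not lie in $A_1$. So one of its closed sides contains one of the sets $A_k$. Among all sides of all lines with this property choose a minimal one, $\Omega$. Let $\Lambda_0=\partial\Omega$, let $\beta_0$ be its vertex, and renumber the cycle so that $A_0\subset\overline\Omega$. For $k\in\Z$ let $\Lambda_k$ be the lines with $f(\Lambda_k)=\Lambda_{k+1}$, and let $\beta_k$ be their vertices.

For $k\le0$, let $\overline U_k$ be the component of $f^{k}(\overline\Omega)$, that is, of the preimage under $f^{|k|}$, that contains $A_k$. Let $U_k$ be its interior. It is a simply connected domain bounded by finitely many disjoint lifts of $\Lambda_0$, and $f:\overline U_{k-1}\to\overline U_k$ is a branched covering. One of the boundary lifts may be $\Lambda_k$. The others have non-periodic landing points and are disjoint from $\Gamma$. Hence
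\begin{equation}\label{bd}
\partial U_k\setminus\Lambda_k\subset\Gamma'\qquad(-4p\le k\le0).
\end{equation}

\begin{lemma}\label{pieces}
$\overline U_k\setminus\Gamma\subset\cW_k$ for all $k\le0$. Consequently, any $p$ consecutive domains $U_k$ are pairwise disjoint, and $U_{k-p}\subset U_k$.
\end{lemma}

\begin{proof}
(a) {\it $\Omega$ meets no $A_j$ other than $A_0$.} Suppose first that $\Omega$ contains at least two sectors at $\beta_0$. By minimality, $\beta_0$ separates $A_0$, so $\beta_0\notin A_j$. If $A_j$ met $\Omega$, it would lie in one of these sectors, against minimality.

Now let $\Omega$ be a sector, and let $W\subset\Omega$ be the basic region adjacent to $\beta_0$. If $A_j$ meets $\Omega$, then by Lemma \ref{sep} one of the sets $A_0,A_j$ meets $\Omega$ but not $W$. Being connected, it lies in a component of $\Omega\setminus W$. Such a component is the closure of a smaller side, again against minimality.

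(b) {\it If $R\subset\Gamma\cap\Omega$ is a ray with vertex $x$, then $A_0$ accumulates at $x$ from both sectors adjacent to $R$.} By Lemma \ref{sector} and (a), every sector at $x$ contained in $\Omega$ meets $A_0$. If $x\ne\beta_0$, the remaining sector at $x$ meets $A_0$ by the minimality of $\Omega$. The claim follows because $A_0$ is connected.

(c) Let a basic region $W$ meet $\overline U_k$. If $U_k\subset W$, then $W$ meets $A_k$. Otherwise $U_k$ contains a ray $R\subset\partial W$, and (b) applies to $f^{|k|}(R)$. Apply an iterate $f^m$ with $m\equiv k\pmod p$. It takes this ray back to $R$ and $A_0$ onto $A_k$, and it is a local homeomorphism at the vertex. So $W$ meets $A_k$.

Finally, $\cW_0\subset\Omega$ gives $U_{-p}\subset U_0$, and we pull this inclusion back.
\end{proof}

Call $k$ a {\it critical time} if $U_k$ contains a critical point. Any $p$ consecutive times include at most $d-1$ critical ones, and
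\begin{equation}\label{deg}
\deg(f^i:U_{k-i}\to U_k)\le 2^{d-1}\qquad(0\le i\le p).
\end{equation}

We say that the level is of {\it type (S)} if $\Lambda_k\subset\partial U_k$ for all $-3p\le k\le0$ and the period $p'$ of $\beta_0$ is less than $p$. Otherwise it is of {\it type (P)}. The letters recall the satellite and primitive cases in degree two.

\begin{lemma}\label{typeP}
At a level of type (P) the sets $A_k$ are pairwise disjoint, and every path that joins two of them and avoids the vertices meets $\Gamma'$.
\end{lemma}

\begin{proof}
Suppose first that $\Lambda_k\not\subset\partial U_k$ for some $k\ge-3p$. Then $\partial U_k\subset\Gamma'$ for all $-4p<k\le-3p$. By Lemma \ref{pieces} these $p$ closed domains are pairwise disjoint, and the claim follows.

In the remaining case the points $\beta_k$, $-p<k\le0$, are distinct, and the corresponding sets $\overline U_k$ are pairwise disjoint. Let $Z_0$ be their union. Suppose a path as in the lemma avoids $\Gamma'$. By (\ref{bd}) it has a subpath $\gamma$ from $\Lambda_i$ to $\Lambda_j$, $i\ne j$, whose interior lies in a component $X_0$ of $\C\setminus Z_0$.

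Let $z$ be an interior point of $\gamma$. If $F(z)\in\partial U_k\subset Z_0$, then $F^2(z)\in\Gamma$, hence $z\in\Gamma$. Then $F(z)\in\Lambda_k$ and so $z\in\Lambda_k$, which is false. Also, $F(\gamma)$ leaves $\Lambda_i$ on the same side as $\gamma$ does. So the interior of $F(\gamma)$ lies in $X_0$ too.

Put $Z_N=\bigcup\{\overline U_k:-(N+1)p<k\le-Np\}$ and $Z=\bigcap_NZ_N$. The set $Z\cup\{\infty\}$ is connected, $F(Z)\subset Z$, and $Z$ contains $\cO$, hence all finite critical values of $F$. So the component $X\supset X_0$ of $\C\setminus Z$ is simply connected. It carries a branch $h$ of $F^{-1}$ that takes $F(\gamma)$ to $\gamma$, and $h(X)\subset X$.

The path $\gamma$ starts on a ray $R\subset\Lambda_i$. The rays close to $R$ on the side of $\gamma$ lie in $X_0$, and on them $h$ is the inverse branch that fixes $R$. For a point $z$ on one of these rays, $h^m(z)$ stays within a bounded hyperbolic distance of $R$ in $\C\setminus J$, and its depth tends to infinity. So $h^m\to\beta_i$ on an open set, and by normality on all of $X$. In the same way $h^m\to\beta_j$, a contradiction.
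\end{proof}

\begin{lemma}\label{typeS}
At a level of type (S) put $q=p/p'$. The $q$ domains $\overline U_k$ with vertex $\beta_j$, where $k$ runs over $p$ consecutive values in $[-3p,0]$, fill a neighborhood of $\beta_j$. The rays of the lines $\Lambda_k$ form a single cycle $R_k\subset\Lambda_k$, $k\in\Z/p\Z$, of period $p$, and each of them has one of these domains on either side. Moreover, $p'\to\infty$ along the levels of type (S).
\end{lemma}

\begin{proof}
Call a sector at $\beta_j$ {\it vacant} if it does not lie on the $U_k$-side of any line $\Lambda_k$ with vertex $\beta_j$. The map $f$ permutes the vacant sectors locally, and $f^{p'}$ fixes no sector. So if vacant sectors exist, there are at least two at each $\beta_j$.

Take a minimal vacant sector $S$, with vertex $\beta_j$. By Lemma \ref{sector} it meets some $U_k$, $-p<k\le0$, and then $\beta_k\ne\beta_j$. The set $\overline U_k$ does not contain $\beta_j$, since the domains are disjoint and $\beta_k$ is the only vertex on $\partial U_k$. So it does not meet $\partial S$, and $\beta_k\in S$. One of the vacant sectors at $\beta_k$ does not contain $\beta_j$. It lies strictly inside $S$, a contradiction.

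Thus there are no vacant sectors. The map $f^{p'}$ permutes the $q$ wedges at $\beta_j$ transitively, hence also the $q$ rays between them. Finally, at least $p/p'$ rays land at $\beta_0$, while each periodic point receives finitely many. So $p'$ cannot stay bounded.
\end{proof}

At a level of type (S) we truncate the domains, putting
$$V_k=\overline U_k\cap D_{10p-k}\qquad(-3p\le k\le0).$$
These are closed Jordan discs, $A_k\subset V_k$, and $V_{k-1}$ is a component of $f^{-1}(V_k)$. The boundary of $V_k$ consists of two arcs with common ends. One is the {\it wall} $\Lambda_k\cap V_k$. The other is denoted by $N_k$ and called the {\it node}. Every point of $N_k$ either has depth $10p-k\le13p$ or lies in $\Gamma'$.

\section{Crowded continua}\label{crowd}

\begin{prop}\label{main}
For each $\delta>0$ the following holds at all sufficiently high levels. Consider a family of at least $\delta p$ pairwise disjoint continua in $D_0$, each of diameter at least $\delta$. Assume that each basic region meets at most one of them, and that each external ray and each disc $\Delta(z)$ meets at most two. Then two of the continua can be joined by a straight segment that lies in $D_{15p}$, contains no vertex, and does not meet $\Gamma'$.
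\end{prop}

\begin{proof}
1. {\it Gaps.} Put $r=\delta/32$. Each continuum crosses a vertical or horizontal strip of a fixed grid of step $8r$. So there is one strip, say $\Sigma=\{|\re z-x_0|\le4r\}$, crossed by $M\ge cp$ of them, where $c=c(\delta)>0$. Replace these by subcontinua $S_1,\dots,S_M$ of $\Sigma$ that join its two sides.

Let $S_j^+$ be the component of $\Sigma\setminus S_j$ that is unbounded from above, and choose the numbering so that $S_1^+\supset S_2^+\supset\cdots$. For $z\in\Sigma$ put $\nu(z)=\#\{j:z\in S_j^+\}$. The sets $\{\nu=j\}$, $0<j<M$, will be called gaps. They lie in a bounded set independent of $n$. If $\nu$ takes values $j<j'$ on a connected subset of $\Sigma$, then this subset meets $S_{j+1},\dots,S_{j'}$. So $\nu$ varies by at most $m$ on a connected subset that meets at most $m$ of the continua.

\smallskip
2. {\it A good block.} Form disjoint blocks $\{|\nu-i|\le10\}$ of $21$ consecutive gaps. Their number is comparable to $M$, and all but $O(\sqrt p)$ of them have area at most $p^{-1/2}$. In such a block consider
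$$E_i=\{z\notin J:\ |\nu(z)-i|\le8,\ |\re z-x_0|\le3r\}.$$
For $z\in E_i$ the disc $\Delta(z)\cap B(z,r)$ lies in the block. For large $p$ this gives $\dist(z,J)\le4p^{-1/4}$. The area of $\{0<\dist(z,J)\le4p^{-1/4}\}$ is $o(1)$, and the sets $E_i$ are disjoint. Hence we can fix a block of area at most $p^{-1/2}$ for which
$$\area E_i=o(1)/p.$$

\smallskip
3. {\it Rays are slow in this block.} Let $z\notin J$ satisfy
\begin{equation}\label{mid}
|\nu(z)-i|\le3,\qquad|\re z-x_0|\le2r.
\end{equation}
Follow the ray through $z$ in either direction, until the depth has changed by $15p$ or the ray reaches $\partial B(z,r/2)$. Call the resulting segment $\sigma$. Then $|\nu-i|\le5$ on $\sigma$. So $\sigma\subset E_i$, all its points have positive depth, and $\Delta(\sigma)\subset E_i$. By (\ref{LA}), $\length\sigma\le\eta$, where $\eta=o(1)$ does not depend on $z$.

In particular $\sigma$ does not reach the circle, so the depth changes along it by the full amount $15p$. We conclude that every point satisfying (\ref{mid}) lies in $D_{15p}$. Moreover, if it is not in $J$, the ray through it stays within distance $\eta$ of it while the depth changes by at most $15p$.

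\smallskip
4. {\it A degree count.} Take a vertical straight line very close to $\re z=x_0$ that contains no vertex. On it take the lowest point of $S_{i+1}$ and the nearest point of $S_i$ below it. They bound a segment $\gamma$ on which $|\nu-i|\le1$. By Step 3, $\gamma\subset D_{15p}$. Suppose that $\gamma$ contains a point $z_0\in\Gamma'$, and put $\Phi=F^4$.

Let $Q$ be the component of $B(z_0,r)\setminus\Gamma$ containing $z_0$. It lies in one basic region, so it meets at most one of the continua. Hence (\ref{mid}) holds on $\overline Q$. By Step 3, $\Phi(\overline Q)\subset D_0$, and $|\Phi(z)-z|\le\eta$ on $\overline Q\cap\Gamma$. The function equal to $\max(|\Phi(z)-z|-\eta,0)$ on $Q$ and to $0$ on the rest of $B(z_0,r)$ is therefore subharmonic, and it is bounded by a constant. Since $\area Q\le p^{-1/2}$, the sub-mean value inequality gives
$$|\Phi(z)-z|\le\eta'=o(1)\quad\mbox{on }\ \overline Q\cap\overline{B(z_0,r/2)}.$$
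We may assume $\eta\le\eta'<r/4$.

Let $Q'\subset Q$ be the component of $B(z_0,r/2)\setminus\Gamma$ containing $z_0$. On $\partial Q'\cap\Gamma$, deform the identity into $\Phi$ by sliding points along their rays. This moves no point by more than $\eta$. By Tietze's theorem, applied to the displacement, the deformation extends to a homotopy from the identity to $\Phi$ on all of $\partial Q'$ that moves no point by more than $\eta'$.

This homotopy avoids every $w\in B(z_0,r/4)\setminus\Gamma$. So the number of $\Phi$-preimages of such a $w$ in $Q'$ is $1$ if $w\in Q'$, and $0$ otherwise. Now $\Phi(Q')$ is an open set containing the point $\Phi(z_0)\in\Gamma\cap B(z_0,r/4)$. It follows that all points near $\Phi(z_0)$ that are not in $\Gamma$ belong to $Q'$, hence to a single basic region. This contradicts (C) of Sect.~\ref{prel}.
\end{proof}

At a level of type (S) put
$$\eps_k=\sup_{s\ge2p}\diam R_k[s,s+5p],\qquad\bar\eps=\frac1p\sum_{k\in\Z/p\Z}\eps_k,\qquad\bar N=\frac1p\sum_{-3p<k\le0}\diam N_k .$$

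\begin{coro}\label{small}
Along the levels of type (P), $\frac1p\sum_k\diam A_k\to0$. Along the levels of type (S), $\bar N\to0$ and $\bar\eps\to0$.
\end{coro}

\begin{proof}
For type (P), suppose that $\delta p$ of the sets $A_k$ have diameter at least $\delta$. They meet no rays and no discs $\Delta(z)$. By Lemma \ref{sep}, Proposition \ref{main} applies to them, and its conclusion contradicts Lemma \ref{typeP}.

For type (S), consider the nodes $N_k$ for $p$ consecutive values of $k$ in $(-3p,0]$. By Lemma \ref{pieces}, a basic region meets at most one of them. They are pairwise disjoint, because different nodes meet $\Gamma$ at different depths. The angles of the rays in $\overline U_k$ form finitely many arcs, each of length at least $d^{-4p}$, and for different $k$ these arcs have disjoint interiors. On a disc $\Delta(z)$ that meets a node, the angle varies by at most $Cd^{-10p}$. So each ray and each disc $\Delta(z)$ meets at most two nodes. No point of a node lies in $D_{15p}\setminus\Gamma'$. Hence Proposition \ref{main} shows that, for each $\delta$ and large $n$, fewer than $\delta p$ of these nodes have diameter at least $\delta$.

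The angles of the $p$ rays $R_k$ differ by at least $d^{-p}$. So for large $p$ the sets $\Delta(R_k[2p,\infty))$ are pairwise disjoint subsets of $D_p\setminus J$. By (\ref{LA}),
$$\bar\eps^{\,2}\le\frac1p\sum_k\eps_k^2\le C\area(D_p\setminus J)\to0.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm:mean}}\label{thm1}

Along the levels of type (P) the theorem follows from Corollary \ref{small}. So consider levels of type (S). Put
$$b(s)=\frac1p\sum_{k\in\Z/p\Z}|R_k(s)-\beta_k|.$$
The main point is to prove that
\begin{equation}\label{goal}
\sup_{s\ge12p}b(s)\to0 .
\end{equation}

\smallskip
1. {\it A holomorphic average.} Fix $\eta>0$. By Lavrentiev's theorem \cite{Ga}, every continuous function on $J$ is a uniform limit of polynomials. So there is a finite set of polynomials, independent of $n$, with the following property: for each $x\in J$ one of them differs from $z\mapsto|z-x|$ by less than $\eta$ on a fixed neighborhood of $J$. Let $L$ be a common Lipschitz constant for them on a disc containing $D_0$.

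Let $h_k$ be such a polynomial for $x=\beta_k$, chosen so that $h_{k+p'}=h_k$. Define
$$H(z)=\frac1p\sum_{i=0}^{p-1}h_i(f^i(z)),\qquad a(s)=\frac1p\sum_{k\in\Z/p\Z}\re h_k(R_k(s)).$$
For large $n$ and $s\in[11p,\infty]$ we have $|a(s)-b(s)|\le\eta$. Since $f^i(R_l(s))=R_{l+i}(s-i)$, we also have
\begin{equation}\label{Ha}
|\re H(R_l(s))-a(s)|\le L\bar\eps\qquad\mbox{whenever }p'\mid l .
\end{equation}

\smallskip
2. {\it Two area estimates.} Let $V$ be the union of the $q$ discs $V_k$ with $-2p<k\le-p$ and $p'|k$. They all have the vertex $\beta_0$. By Lemma \ref{typeS}, $\partial V$ is contained in the union $Y$ of their nodes and of those points of their walls whose depth is in $[11p,12p]$.

For each of these discs, (\ref{deg}) and the disjointness in Lemma \ref{pieces} give
$$\int_{V_k}|H'|^2\le\frac{L^2}p\sum_{i=0}^{p-1}\int_{V_k}|(f^i)'|^2\le\frac{C}p\sum_{i=0}^{p-1}\area V_{k+i}\le\frac Cp .$$
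Here and in the rest of the proof $C$ may depend on $\eta$. For $z$ in the interior of $V_k$ put
$$\lambda(z)=\frac1p\sum_{i=1}^{p}\ \sum_{w\in V_{k-i},\ f^i(w)=z}\frac1{|(f^i)'(w)|}.$$
In the same way,
$$\int_{V_k}\lambda^2\le\frac Cp\sum_{i=1}^p\area V_{k-i}\le\frac Cp .$$
For $c\in\mathbb R$ let $\ell(c)$ be the integral of $\lambda\,|dz|$ over $V\cap\{\re H=c\}$. We may assume that $H$ is not constant, since otherwise the conclusion of Step 4 is trivial. By the coarea formula and the Cauchy--Schwarz inequality,
\begin{equation}\label{coarea}
\int\ell(c)\,dc=\int_V\lambda|H'|\le\frac{Cq}p=\frac C{p'}\to0 .
\end{equation}

\smallskip
3. {\it Level curves.} Let $I$ be the interval of values of $\re H$ on $R_0[12p,\infty]$. We claim that for every regular value $c\in I$,
\begin{equation}\label{level}
|c-a(12p)|\le L\,(\ell(c)+\bar N+3\bar\eps).
\end{equation}

Since $H$ is a polynomial, the level curve $\re H=c$ through a point of $R_0[12p,\infty]$ is unbounded. Follow it until it first meets $Y$. If this happens on a wall, then (\ref{level}) follows from (\ref{Ha}) and the definition of $\bar\eps$.

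Otherwise it happens at a point of a node $N_k$ that is not on a wall. Let $\gamma$ be the part of the curve from its last intersection with the walls to this point. Then $\gamma$ runs in the interior of $V_k$, and it starts at a point $R_l(s)\in\Lambda_k$ with $p'|l$ and $s\in[12p,\infty]$.

For $1\le i\le p$, lift $\gamma$ under the branched covering $f^i:V_{k-i}\to V_k$, starting at the point $R_{l-i}(s+i)$ of the wall of $V_{k-i}$. The lift $\gamma_i$ ends on $\partial V_{k-i}$ but not on the wall, hence on $N_{k-i}$. This node contains the point $R_{l-i}(10p-k+i)$, whose depth is in $[11p,13p]$. Therefore
$$|R_{l-i}(s)-R_{l-i}(12p)|\le\length\gamma_i+\diam N_{k-i}+2\eps_{l-i}.$$
By the definition of $\lambda$, the mean of $\length\gamma_i$ over $i$ is at most $\ell(c)$. As $l-i$ runs over all residues modulo $p$, we get
$$|a(s)-a(12p)|\le L\,(\ell(c)+\bar N+2\bar\eps).$$
By (\ref{Ha}), $|c-a(s)|\le L\bar\eps$. This proves (\ref{level}).

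\smallskip
4. Integrate (\ref{level}) over $I$ and use (\ref{coarea}) and Corollary \ref{small}. We obtain $|I|^2/4\le o(1)+o(1)|I|$, so $|I|\to0$. By (\ref{Ha}), $a(s)=a(\infty)+o(1)$ uniformly in $s\ge12p$. As $b(\infty)=0$, this gives $b(s)\le2\eta+o(1)$. Since $\eta$ is arbitrary, (\ref{goal}) follows.

\smallskip
5. {\it From the rays to the small Julia set.} Consider the subharmonic function
$$\Psi(z)=\frac1p\sum_{i=0}^{p-1}|f^i(z)-\beta_i|$$
on $V_{-p}\supset A_0$. If $z\in\partial V_{-p}$, then $f^i(z)\in\partial V_{i-p}$. So the orbit of $z$ lies in the nodes up to some time, and on the walls from then on.

While it is in the nodes,
$$|f^i(z)-\beta_i|\le\diam N_{i-p}+\eps_i+|R_i(12p)-\beta_i| .$$
While it is on the walls, $f^i(z)=R_{l+i}(s-i)$ for some fixed $l$ divisible by $p'$ and some fixed $s\in[11p,\infty]$. With $s'=\max(s,12p)$ we then have
$$|f^i(z)-\beta_i|\le\eps_{l+i}+|R_{l+i}(s')-\beta_{l+i}| .$$
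Hence $\Psi\le\bar N+2\bar\eps+2\sup_{s\ge12p}b(s)=o(1)$ on $\partial V_{-p}$. By the maximum principle the same bound holds on $A_0$. By the triangle inequality and (A) of Sect.~\ref{prel}, $\delta_n\to0$. \qed

\section{Proof of Theorem \ref{thm:erg} and of the corollaries}\label{thm2}

1. {\it Uniqueness and the isomorphism.} Let $\mu,\mu'$ be invariant probability measures on $J_\infty$. Both project to the Haar measure. Let $\mu_y,\mu'_y$ be their conditional measures on the fibers $\pi^{-1}(y)$. The measure $\varkappa=\int\mu_y\times\mu_y'\,dy$ is invariant under $f\times f$, and it is carried by pairs of points that lie in a common $J_{n,k}$ for every $n$. So
$$\int\dist(z,w)\,d\varkappa\le\delta_n\to0 .$$
Thus for almost every $y$ the measures $\mu_y$ and $\mu'_y$ are one and the same point mass. This proves that $\mu$ is unique and that $\pi$ is an isomorphism. In particular, almost every $x$ has a well-defined backward orbit $(x_{-i})$ in $J_\infty$.

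\smallskip
2. {\it Tools for the exponent.} By \cite{Pr}, $\chi(\mu)\ge0$. Suppose that $\chi(\mu)>0$. By Pesin theory \cite[Sect.~11.2]{PU} there is $\kappa>0$ with the following property. For each $\eps>0$ there are $r>0$, $C_1$ and a set $\cG$ with $\mu(\cG)>1-\eps$ such that, for $x\in\cG$ and $i\ge0$, the component $B_i(x)$ of $f^{-i}(B(x,r))$ containing $x_{-i}$ is mapped univalently by $f^i$, and
\begin{equation}\label{pesin}
\diam B_i(x)\le C_1e^{-\kappa i}.
\end{equation}
Quasiconformal maps and their inverses are H\"older continuous, so this property survives the straightening in (A) of Sect.~\ref{prel}, with another $\kappa>0$. It is the only consequence of $\chi(\mu)>0$ that we use. So we may again assume (\ref{R}).

We also need \cite[Lemma 3.4]{DPU}: there are $L_1\ge1$ and $\rho>0$ such that, for all $x\in J$, $u>0$ and $i\ge0$,
\begin{equation}\label{dpu}
\mbox{every component of }f^{-i}(B(x,u))\mbox{ has diameter at most }L_1^iu^\rho .
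\end{equation}
Fix $\theta\in(0,1)$ with $\theta\log L_1<\kappa\rho$.

Observe that
\begin{equation}\label{big}
A_k\not\subset B(x,r)\quad\mbox{for }x\in\cG\cap A_k .
\end{equation}
Otherwise $A_k$, which is connected and contains $x_{-p}$, would lie in $B_p(x)$; but $F$ is not injective on $A_k$.

Each $A_k$ has measure $1/p$, so at least $(1-\eps)p$ of them meet $\cG$. By (\ref{big}) and Corollary \ref{small}, only finitely many levels are of type (P).

\smallskip
3. {\it Choice of constants.} Pass to a subsequence of levels of type (S) along which the sets $\{k/p:\ k\mbox{ critical},\ -4p\le k\le0\}$ converge to a finite set. Choose $0<\tau<1/(4d)$ such that distinct points of the limit set are more than $3\tau$ apart. Call $k$ {\it free} if there is no critical time in $[k-\tau p,k)$. Take $\eps=\theta\tau/100$ in Step 2, and let $r$ and $\cG$ correspond to it.

Call $k\in(-3p,-p]$ {\it good} if the following hold:
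\begin{itemize}
\item $\diam N_k<r/100$, and $\eps_l<r/100$ for both rays $R_l$ of $\Lambda_k$;
\item some $x\in\cG\cap A_k$ is joined to $N_k$ by a connected subset of $V_k$ of diameter less than $r/100$.
\end{itemize}

\smallskip
4. {\it For large $n$, at most $5\eps p$ times in $(-3p,-p]$ are not good.} By Corollary \ref{small} the first condition fails for $o(p)$ times only. The same is true of the condition $\area V_{k+p}<(r/100)^2$, by disjointness. The set of $y\in\cG$ with $y_{-p}\in\cG$ has measure at least $1-2\eps$, so it misses $A_k$ for at most $4\eps p$ of our $2p$ times.

Take $k$ outside these exceptional sets, and such a point $y\in A_k$. A segment in $V_{k+p}$ of length less than $r/100$ joins $y$ to $\partial V_{k+p}$. By (\ref{big}), $\partial V_{k+p}\not\subset B(y,r)$. So we can continue the segment by an arc $\sigma\subset\partial V_{k+p}$, up to its first point at distance $r/2$ from $y$.

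Pull the segment and the arc back into $B_p(y)$. We obtain a connected subset of $V_k$, of diameter $o(1)$, which contains $x=y_{-p}$ and an arc $\sigma'\subset\partial V_k$ with $F(\sigma')=\sigma$. The map $F$ moves the points of the wall of $V_k$ by less than $r/100$, while $\diam\sigma>r/4$. So $\sigma'$ is not contained in the wall. It therefore meets $N_k$, and $k$ is good.

\smallskip
5. {\it Going once around the cycle.} Choose a good free time $k_0\in(-2p,-p]$, with its point $x$. The node $N_{k_0}$ lies in $B(x,r/50)$. By (\ref{big}), one of the two rays of the wall leaves $B(x,r)$. Let $\sigma_{k_0}$ be the arc of this ray from its end in $N_{k_0}$ to its first point at distance $r/2$ from $x$.

For $k<k_0$ let $\sigma_k$ be the pullback of $\sigma_{k_0}$ along the cycle of periodic rays. For $k\ge-3p$ it is an arc in the wall of $V_k$ that starts in $N_k$. The arc $\sigma_{k_0-p}$ is $\sigma_{k_0}$ shifted along the same ray by $p$ in depth. Hence
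\begin{equation}\label{long}
\diam\sigma_{k_0-p}>r/4 .
\end{equation}

Suppose that $k\le k_0$ is good and free, with its point $x$, and that $\sigma_k\subset B(x,r)$. This holds for $k=k_0$. Let $m\ge\tau p-1$ be the largest number such that none of $k-1,\dots,k-m$ is critical. The arc $\sigma_k$ is joined to $x$ inside $V_k\cap B(x,r)$. For $i\le m$, as long as $k-i\ge-3p$, the map $f^i:V_{k-i}\to V_k$ is a homeomorphism, and so $\sigma_{k-i}\subset B_i(x)$. Apply (\ref{pesin}) up to $i=m$, and then (\ref{dpu}) for at most $\theta\tau p$ further steps. By the choice of $\theta$,
\begin{equation}\label{short}
\diam\sigma_{k-i}=o(1)\quad\mbox{if }\ \tfrac12\theta\tau p\le i\le m+\theta\tau p\ \mbox{ and }\ k-i\ge-3p .
\end{equation}

Suppose this range of times does not reach $k_0-p$. Consider the times $k'$ between $k-m-\frac12\theta\tau p$ and $k-m-\frac14\theta\tau p$. They are all free for large $n$, by the choice of $\tau$, because $k-m-1$ is critical. By Step 4 one of them is good. By (\ref{short}), the arc $\sigma_{k'}$ has diameter $o(1)$. As it starts in $N_{k'}$, it lies in the ball of radius $r$ around the point attached to $k'$. So we can repeat the argument from $k'$.

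The new range in (\ref{short}) leaves no gap after the old one, and each repetition goes back by at least $\tau p-1$. After a bounded number of repetitions we obtain $\diam\sigma_{k_0-p}=o(1)$. This contradicts (\ref{long}). Hence $\chi(\mu)=0$, and Theorem \ref{thm:erg} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor:shen}]
For any points $z_m\in J_\infty$, the measures $\frac1m\sum_{i<m}\delta_{f^i(z_m)}$ converge to $\mu$, by uniqueness. The function $\log|Df|$ is upper semicontinuous. Hence $\limsup\frac1m\log|Df^m(z_m)|\le\chi(\mu)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:phys}]
If an orbit converges to $J_\infty$, every limit of its empirical measures is an invariant measure on $J_\infty$, so it equals $\mu$. Every non-empty compact invariant subset of $J_\infty$ carries an invariant measure, so it contains $\supp\mu$. This gives the second claim. Finally, for a polynomial, the orbit of almost every point of $J(f)$ converges to the postcritical set \cite[Theorem 3.9]{mcm}.
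\end{proof}

\section{Final remarks}

1. If infinitely many levels are of type (P), then Corollary \ref{small} gives more than Theorem \ref{thm:mean}: almost every fiber of $\pi$ is a single point. We do not know whether this holds in general. At a level of type (S), our argument shows that each orbit in a small Julia set spends most of its time near the cycle $(\beta_k)$. It does not exclude that most of the rays $R_k$ have long tails, with different parts of the tail far from $\beta_k$ at different times.

2. Corollary \ref{cor:shen} is an upper bound. For $z^d+c$ the lower Lyapunov exponent at $c$ is non-negative by \cite{LPS}, so the exponent at $c$ exists and equals zero. We make no claim about the lower exponent when there are several critical points.

3. Lim \cite{Lim} conjectures that, for unicritical polynomials, $J_\infty$ coincides with the postcritical set. Corollary \ref{cor:phys} shows that no invariant measure can detect a difference between the two sets. The topological statement is not addressed here.

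\end{document}
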